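\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\def\AA{\mathbb{A}}\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\SU{{\rm SU}}\def\PGL{{\rm PGL}}
\def\End{{\rm End}}\def\Gal{{\rm Gal}}\def\Ind{{\rm Ind}}\def\rec{{\rm rec}}
\def\qlb{\overline{\QQ}_\ell}\def\zlb{\overline{\ZZ}_\ell}\def\flb{\overline{\FF}_\ell}
\def\rb{\overline{\rho}}
\def\Aa{\mathscr{A}}\def\Bb{\mathscr{B}}\def\Gg{\mathscr{G}}\def\Hh{\mathscr{H}}
\def\Ll{\mathscr{L}}\def\Pp{\mathscr{P}}\def\Vv{\mathscr{V}}
\def\A{\mathsf{A}}\def\M{\mathsf{M}}

\title[Exterior square transfer and congruences]{Exterior square transfer for conjugate self-dual representations and congruences between types}
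\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a CM field and $\pi$ be a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_n(\AA_F)$ whose exterior square has regular weight. We prove that, when $n$ is prime, the exterior square of $\pi$ is automorphic, with compatibility at every place. The same holds when $n$ is a power of an odd prime, under an irreducibility assumption. The exterior square transfer was known for $n\leqslant4$. For any odd $n$ and any $k$, under the analogous assumptions, we also prove that the existence of the $k$th exterior power of $\pi$ depends only on the weight and the central character of $\pi$. The proof rests on a congruence between two types on a definite unitary group, which we apply to the projector onto the forms that have a transfer.
\end{abstract}

\maketitle

\noindent Mathematics Subject Classification: 11F70, 11F80, 11F33

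\noindent Keywords and Phrases: Automorphic representation, Congruence, Definite unitary group, Exterior square, Functorial transfer

\section{Introduction}

\subsection{}

Let $F$ be a number field and $\pi$ be a cuspidal automorphic representation of $\GL_n(\AA_F)$. Fix an integer $k$ and set $N=\binom nk$. The principle of functoriality predicts an isobaric automorphic representation $\Pi$ of $\GL_N(\AA_F)$ such that
\begin{equation}\label{lift}
\rec(\Pi_w)\simeq\wedge^k\rec(\pi_w)
\end{equation}
for all places $w$ of $F$, where $\rec$ is the local Langlands correspondence.

The first non-trivial case is $(n,k)=(4,2)$. It was solved by Kim \cite{Kim}, and Henniart \cite{He} completed the local compatibility. As far as we know, the exterior square transfer has remained open for every $n\geqslant5$. For regular algebraic, conjugate self-dual representations whose exterior square is regular, the results of \cite{BLGGT,PT} provide $\Pi$ over some uncontrolled extension of $F$ only.

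\subsection{}

From now on, $F$ is an imaginary CM field, $n\geqslant5$ is odd, $2\leqslant k\leqslant n-2$, and $\pi$ is regular algebraic and conjugate self-dual. At an embedding $j:F\to\CC$, the parameter of $\pi$ is a sum of characters $z\mapsto(z/\overline z)^{a_{j,i}}$, for distinct integers $a_{j,1},\dots,a_{j,n}$. We call this family of integers the \emph{weight} of $\pi$. We say that $\pi$ is \emph{$k$-regular} if, for each $j$, the $N$ sums $\sum_{i\in I}a_{j,i}$ with $|I|=k$ are distinct.

To an isomorphism $\iota:\qlb\to\CC$ is attached an $\ell$-adic Galois representation $\rho_{\pi,\iota}$. We say that $\pi$ is \emph{$k$-irreducible} if the primes $\ell$ such that $\wedge^k\rho_{\pi,\iota}$ is irreducible for some $\iota$ form a set of positive upper Dirichlet density. A $k$-regular $\pi$ with a Steinberg component has this property (Lemma \ref{steinberg}). Our main result is the following.

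\begin{theo}\label{MAIN}
Let $\pi$ be a regular algebraic, conjugate self-dual, $2$-regular cuspidal automorphic representation of $\GL_n(\AA_F)$. Assume that
\begin{enumerate}
\item either $n$ is a prime number,
\item or $n$ is a power of an odd prime and $\pi$ is $2$-irreducible.
\end{enumerate}
Then there is an isobaric automorphic representation $\Pi$ of $\GL_{n(n-1)/2}(\AA_F)$ such that $\rec(\Pi_w)$ is isomorphic to $\wedge^2\rec(\pi_w)$ for all places $w$. If $\pi$ is $2$-irreducible, $\Pi$ is cuspidal.
\end{theo}

We deduce it from a statement which holds for all odd $n$ and all $k$.

\begin{theo}\label{RIGID}
Let $\pi_1,\pi_2$ be regular algebraic, conjugate self-dual, cuspidal automorphic representations of $\GL_n(\AA_F)$, with the same weight and the same central character. Assume that both are $k$-regular and $k$-irreducible. Then $\wedge^k\rho_{\pi_1,\iota}$ is automorphic if and only if $\wedge^k\rho_{\pi_2,\iota}$ is.
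\end{theo}

It is thus enough to know one example. When $n$ is a prime power, the affine group of $\FF_n$ is solvable and $2$-transitive, and an example for $k=2$ comes from a Hecke character.

\subsection{}

Our starting point is the method by which M\'inguez and S\'echerre \cite{MS}, after Khare \cite{Kh} and Vign\'eras \cite{Vi2}, study congruences in the local transfer for classical groups. On a group which is compact at infinity, local types with the same reduction give rise to the same space of mod $\ell$ automorphic forms. A supercuspidal type at an auxiliary place keeps the base change to $\GL_n$ cuspidal, and congruences can then be read on Galois representations. In \cite{MS} this serves to carry a system of Hecke eigenvalues from one type to another. We use it to carry an \emph{operator}, together with an archimedean estimate which we can prove for one of the two types only. The pair of types we need is that of Taylor \cite{Ta}.

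The plan of propagating functoriality along congruences is due to Dieulefait, and Dieulefait--Pacetti \cite{DP} formulate it for $\GL_2$ as a connectedness problem for Hecke algebras. Newton--Thorne \cite{NT} carry out a related plan for symmetric powers. Our use of positivity has a model in Mazur's proof that the Hecke algebra of $J_0(p)$ has connected spectrum (\cite{Ma} II.10), and in the Eichler--Kneser theorem on orthogonal decompositions of lattices.

\subsection{}

Let us describe the proof of Theorem \ref{RIGID}. In Sections \ref{S2} and \ref{S3}, we move $\pi_1$ and $\pi_2$ into one space of forms on a definite unitary group, in which all residual Galois representations have large image. This adapts the good dihedral primes of Khare--Wintenberger \cite{KW}.

Let $e$ be the projector onto the forms whose exterior power is automorphic. Automorphy lifting theorems show that $e$ is $\ell$-integral for almost all $\ell$. At the other primes they apply to one component of a local deformation ring at a time, and little is known about these components (see \cite{BLL}). We get round this as follows.
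\begin{enumerate}
\item Add Iwahori level at a finite set $Q$ of auxiliary places, with a generic character $\chi_Q$ of fixed prime order $r$. Using \cite{EG} and \cite{LLLM}, we bound the denominator of $e$ independently of $Q$ (Sections \ref{S4} and \ref{S6}).
\item As $e$ is an orthogonal projector, the number of non-zero entries in a row of its matrix is then bounded independently of $Q$.
\item As $\chi_Q$ is congruent to $1$, the same bound holds mod $r$ for the trivial character. There, the operators for the various sets $Q$ are compatible with each other.
\item Such a compatible family of sparse operators comes from a Hecke operator (Section \ref{S5}). The Hecke algebra in question is a domain, so $e$ is $0$ or $1$.
\end{enumerate}

\subsection{}

Let us say what is left open. We prove nothing for even $n$, nor for weights which are not $k$-regular. For odd $n$ which is not a prime power, and for $3\leqslant k\leqslant n-3$, Theorem \ref{RIGID} applies but we have no example to start from. The parity of $n$ is used at the prime $2$ in Proposition \ref{propagate}, and in Lemma \ref{support}.

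\section*{Notation}

We write $F^+$ for the maximal totally real subfield of $F$, $c$ for complex conjugation, $G_F$ for the absolute Galois group, $I_w$ for the inertia group and $q_w$ for the residue cardinality at a finite place $w$, and $\varepsilon$ for the cyclotomic character. A bar denotes semi-simplified reduction. By a \emph{solvable CM extension} of $F$ we mean its compositum with a finite solvable totally real Galois extension of $F^+$. The latter can be chosen linearly disjoint from a given number field and with prescribed Galois completions at finitely many finite places (\cite{CHT} Lemma 4.1.2).

We write $\wedge=\wedge^k$, and $\Aa(F)$ for the set of regular algebraic, conjugate self-dual, $k$-regular cuspidal automorphic representations of $\GL_n(\AA_F)$. For $\pi\in\Aa(F)$, let $h$ be the largest of the differences $a_{j,i}-a_{j,i'}$. The semi-simple representation $\rho=\rho_{\pi,\iota}$ of $G_F$ satisfies $\rho^c\simeq\rho^\vee$. It is de Rham, with Hodge--Tate numbers given by the weight, and its Frobenius-semi-simplified Weil--Deligne representation at any finite place $w$ is $\iota^{-1}\rec(\pi_w)$ (\cite{BLGGT} Theorem 2.1.1 and \cite{Ca}, twisted by $\varepsilon^{(n-1)/2}$).

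\section{Automorphy lifting}\label{S2}

In this section, we collect the lifting theorems we need and apply them to exterior powers.

\subsection{}\label{basechange}

A representation of $G_F$ is \emph{automorphic} if it is attached through $\iota$ to a regular algebraic, polarizable, cuspidal representation (\cite{BLGGT} \S2.1). By \cite{Cl} Th\'eor\`eme 3.13, the choice of $\iota$ does not matter. We say that $\pi\in\Aa(F)$ \emph{transfers} if $\wedge\rho_{\pi,\iota}$ is automorphic. This is independent of $(\ell,\iota)$ by Chebotarev's theorem. By local-global compatibility, it implies that \eqref{lift} holds at all places for a cuspidal $\Pi$.

Let $F'/F$ be a solvable CM extension. A polarized representation of $G_F$ which is irreducible on $G_{F'}$ is automorphic if and only if its restriction is (\cite{BLGGT} Lemma 2.2.2). Thus, if $\wedge\rho_{\pi,\iota}$ is irreducible on $G_{F'}$, then $\pi$ transfers if and only if its base change to $F'$ does.

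\subsection{}\label{connect}

Let $L$ be an $\ell$-adic field. Two potentially crystalline representations $G_L\to\GL_n(\zlb)$ \emph{connect} if, up to conjugacy, they have the same reduction and lie on one irreducible component of a potentially crystalline lifting ring over $\qlb$ (\cite{BLGGT} \S1.4). The generic fibres of these rings are formally smooth \cite{Ki}, so this is an equivalence relation. It is preserved by restriction, by duality and by $\wedge$.

We say that they \emph{potentially connect} if they connect over some finite extension of $L$. This does not depend on the choice of lattices (\cite{BLGGT}, proof of Lemma 1.4.1).

Suppose that $L/\QQ_\ell$ is unramified. Crystalline representations whose Hodge--Tate numbers lie, at each embedding, in an interval of length $\ell-2$ are potentially diagonalizable. Two of them with the same regular weight and the same reduction connect (\cite{BLGGT} Lemma 1.4.3, \cite{CHT} Lemma 2.4.1).

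\subsection{}

A finite irreducible subgroup $H$ of $\GL(V)$, with $V$ an $\flb$-vector space, is \emph{adequate} if $H^1(H,\flb)$ and $H^1(H,\End(V)/\flb)$ vanish and the semi-simple elements of $H$ span $\End(V)$ (\cite{GHT} \S1).

\begin{theo}\label{ALT}
Let $\sigma,\sigma':G_F\to\GL_m(\zlb)$ be almost everywhere unramified and de Rham of regular weight, with the same reduction. Suppose that each of them carries a perfect symmetric pairing such that $\langle gx,cgc\,y\rangle=\varepsilon(g)^{1-m}\langle x,y\rangle$, where $c\in G_{F^+}$ is a complex conjugation. If $\sigma'$ is automorphic, then so is $\sigma$ in each of the following cases.
\begin{enumerate}
\item {\rm(\cite{BLGGT} Theorem 4.2.1.)} One has $\ell\geqslant2(m+1)$ and $\zeta_\ell\notin F$, the restriction of $\overline\sigma$ to $G_{F(\zeta_\ell)}$ is irreducible, and $\sigma,\sigma'$ are potentially diagonalizable above $\ell$.
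\item {\rm(\cite{Th} Theorem 5.1.)} The group $\overline\sigma(G_{F(\zeta_\ell)})$ is adequate, and $\sigma,\sigma'$ are unramified away from $\ell$ and connect at the places above $\ell$. If $\ell=2$ and $m$ is even, $\overline\sigma$ is moreover strongly residually odd, that is, the reduction of the pairing is not alternating for some choice of $c$.
\end{enumerate}
\end{theo}

\subsection{}

Let $q_0$ be an integer. We call a finite subgroup $H$ of $\GL_n(\flb)$ \emph{large} if it has a normal subgroup $H_0$ conjugate to $\SL_n(\FF_q)$ or $\SU_n(\FF_q)$, for some power $q\geqslant q_0$ of $\ell$.

If ${\rm Fr}$ is the Frobenius map defining $H_0$, then $g^{-1}{\rm Fr}(g)$ centralizes $H_0$ for $g\in H$, so it is a scalar. This scalar and the determinant embed $H/H_0$ in $\flb^\times\times\flb^\times$. Hence $H/H_0$ is abelian of order prime to $\ell$. Since $H_0$ is perfect, a Galois representation with large image keeps a large image over any solvable Galois extension.

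\begin{lemm}\label{adequate}
One can choose $q_0$, depending only on $n$, such that the following holds for all $\ell$ and all $H_0$ as above. Any finite subgroup of $\GL_N(\flb)$ containing $\wedge H_0$ with index prime to $\ell$ is adequate.
\end{lemm}

\begin{proof}
The module $V=\wedge(\flb^n)$ has restricted highest weight, so it is irreducible for $H_0$. If $\ell>2N+2$, the result is \cite{GHT} Theorem 1.1. We may thus fix $\ell$. By restriction and inflation, it suffices to check the three conditions for $H_0$ acting on $V$, when $q$ is large.

The group $H_0$ is perfect with trivial Schur multiplier, so $H^i(H_0,\flb)=0$ for $i=1,2$. By the theory of generic cohomology \cite{CPSK,Av}, for $q$ large, $H^1(H_0,\End V)$ is isomorphic to the group of rational self-extensions of a high Frobenius twist of $V$. A simple rational module has no self-extension, so this group is zero. Hence $H^1(H_0,\End(V)/\flb)=0$.

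For $q$ large, the diagonal torus of $H_0$ acts on $V$ by $N$ distinct characters. The span of the semi-simple elements of $H_0$ thus contains the projectors $E_I$ onto the weight lines, and their conjugates. If a linear form $\mu$ kills this span, the regular functions $g\mapsto\mu(gE_Ig^{-1})$ on $\SL_n$ have bounded degree and vanish on $H_0$. They are therefore zero for $q$ large. Then $\mu$ kills the semi-simple elements of $\SL_n(\flb)$, which are dense, so $\mu=0$.
\end{proof}

We fix such a $q_0$. A prime $\ell$ is \emph{good} for $\pi$ if $\ell>\max(2N+2,h+1)$, $\ell$ is unramified in $F$ and $\pi$ is unramified above $\ell$.

\begin{prop}\label{propagate}
Let $\pi,\pi'\in\Aa(F)$ be such that the $\ell$-adic representations $\rho=\rho_{\pi,\iota}$ and $\rho'=\rho_{\pi',\iota'}$ have isomorphic reductions. Assume one of the following.
\begin{enumerate}
\item The prime $\ell$ is good for $\pi$ and $\pi'$, and $\wedge\rb$ is irreducible on $G_{F(\zeta_\ell)}$.
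\item The image of $\rb$ is large, all local parameters of $\pi$ and $\pi'$ have zero monodromy, and $\rho,\rho'$ potentially connect at all places above $\ell$.
\end{enumerate}
Then $\pi$ transfers if and only if $\pi'$ does.
\end{prop}

\begin{proof}
As $\rb$ is irreducible, the isomorphism $\rho^c\simeq\rho^\vee$ gives a perfect pairing on a stable lattice. It is symmetric because $n$ is odd, and the same goes for $\rho'$. Choose an algebraic character $\nu$ of $G_F$ with $\nu\nu^c=\varepsilon^{1-N}$ (\cite{BLGGT} Lemma A.2.5). We apply Theorem \ref{ALT} to $\wedge\rho\otimes\nu$ and $\wedge\rho'\otimes\nu$. Case (1) follows from Paragraph \ref{connect}.

In case (2), pass to a solvable CM extension over which these two representations are unramified away from $\ell$ and connect above $\ell$. Adequacy is given by Lemma \ref{adequate}. If $\ell=2$, the pairing on $\rb$ is not alternating, since $n$ is odd. It thus has an orthonormal basis, and so has the induced pairing on $\wedge\rb$. The latter is therefore not alternating. We conclude by Paragraph \ref{basechange}.
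\end{proof}

\begin{prop}\label{change}
Suppose that $F/F^+$ is unramified at all finite places. Let $\pi\in\Aa(F)$ and $\rho=\rho_{\pi,\iota}$. Assume that $\ell$ is good for $\pi$, that the places of $F^+$ above $\ell$ split in $F$, and that $\wedge\rb$ is irreducible on $G_{F(\zeta_\ell)}$. Let $S$ be a finite set of finite places of $F$ prime to $\ell$, disjoint from $S^c$, such that $\rb$ and $\det\rho$ are unramified away from $\ell$ and $S\cup S^c$. For $w\in S$, let $\rho_w$ be a lift of $\rb|_{G_{F_w}}$ which is the parameter of a generic representation and satisfies $\det\rho_w=\det\rho$ on $I_w$.

Then there is a $\pi'\in\Aa(F)$, with the same weight and central character as $\pi$, such that
\begin{enumerate}
\item $\pi'$ is unramified outside $S\cup S^c$, and $\rho_{\pi',\iota}\simeq\rho_w$ on $I_w$ for $w\in S$,
\item $\pi'$ transfers if and only if $\pi$ does.
\end{enumerate}
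\end{prop}

\begin{proof}
Above $\ell$, the representation $\rho$ is potentially diagonalizable. Thus \cite{BLGGT} Theorem 4.4.1 gives a conjugate self-dual $\pi'$, unramified away from $\ell$ and $S\cup S^c$, such that $\rho'=\rho_{\pi',\iota}$ lifts $\rb$, connects to $\rho$ above $\ell$ and connects to $\rho_w$ at $w\in S$. In particular $\pi'$ is unramified above $\ell$ and has the weight of $\pi$. By genericity and \cite{BLGGT} Lemmas 1.3.2 and 1.3.4, we have $\rho'\simeq\rho_w$ on $I_w$.

The character $\det\rho'/\det\rho$ is everywhere unramified and of $\ell$-power order. As $\ell\nmid n$, twisting $\pi'$ by a power of it makes the central characters equal. Assertion (2) follows from Proposition \ref{propagate}(1).
\end{proof}

\section{Forcing large residual images}\label{S3}

In this section, we replace the representations of Theorem \ref{RIGID} by two representations with the same local types. These types will force a large residual image at every prime.

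\subsection{}

Fix a weight. Let $\Ll$ be the set of extensions of $F$ of degree at most $n$ which ramify only above primes that are at most $nh+1$ or are ramified in $F$. It is finite, by Hermite's theorem. Given a prime $t>n$, a place $w$ of $F$ is \emph{$t$-admissible} if $F_w=\QQ_p$ with $p>nht+1$.

We say that $\pi\in\Aa(F)$ is \emph{mild} if, at each place $w$ where it ramifies, $\rec(\pi_w)$ has zero monodromy, the image of $I_w$ has prime order $t_w>n$, and $w$ is $t_w$-admissible.

\begin{defi}
A \emph{marker} consists of a prime $t>\max(n,q_0)$, two $t$-admissible places $u,u'$ of different residue characteristics, and complex characters $\theta$ of $I_u$ and $\psi$ of $I_{u'}$ of order $t$, such that
\begin{itemize}
\item $u$ splits completely in every field of $\Ll$, and $q_u$ has order $n$ mod $t$,
\item $q_{u'}\equiv1$ mod $t$.
\end{itemize}
Its \emph{primes} are $t$, $q_u$ and $q_{u'}$. A representation $\pi$ \emph{carries} this marker if
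\[
\rec(\pi_u)|_{I_u}\simeq\bigoplus_{i=0}^{n-1}\theta^{q_u^i},
\qquad
\rec(\pi_{u'})|_{I_{u'}}\simeq\psi^{1-n}\oplus\psi\oplus\dots\oplus\psi.
\]
\end{defi}

We will use the following theorem of Wagner \cite{Wa} (see also the classification recalled in \cite{KM} \S1). For $n\geqslant5$, a finite irreducible subgroup of $\GL_n(\flb)$ generated by pseudo-reflections of odd prime order different from $\ell$ has derived group conjugate to some $\SL_n(\FF_q)$ or $\SU_n(\FF_q)$. Note that such a group is automatically primitive, as these pseudo-reflections fix each block of any system of imprimitivity.

\begin{prop}\label{large}
Let $\pi$ be mild and carry a marker. If $\ell$ is not a prime of this marker, the image $H$ of $\rb=\rb_{\pi,\iota}$ is large.
\end{prop}

\begin{proof}
The restriction of $\rb$ to $G_{F_u}$ is irreducible, because Frobenius permutes cyclically $n$ distinct characters of $I_u$.

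Suppose that $H$ permutes transitively the $d>1$ blocks of a system of imprimitivity. Let $L/F$ be the extension defined by the stabilizer of a block. We claim that $L\in\Ll$. Let $w$ be a place above a prime which is larger than $nh+1$ and unramified in $F$. Put $t_w=1$ if $\pi_w$ is unramified. If $w\nmid\ell$, the order of $\rb(I_w)$ divides $t_w$, so $L$ is unramified at $w$.

Suppose that $w$ divides $\ell$. Then $\rho_{\pi,\iota}$ becomes crystalline over an extension of absolute ramification index $t_w$. The inertia group $I'$ of this extension has the same image in $\mathfrak S_d$ as $I_w$, and this image is tame. If a generator of it has a cycle of length $m>1$, then two of the characters of $I'$ occurring in the semi-simplification of $\rb|_{I'}$ have a ratio of order $m$. After a twist, the Hodge--Tate numbers are in $[0,h]$, so the tame inertia weights are in $[0,ht_w]$ by \cite{Cr}. The ratio is thus the $s$th power of a fundamental character of some level $f$, with $s=\sum_{i<f}s_i\ell^i$ and $|s_i|\leqslant ht_w$. As $mht_w<\ell-1$, we have $|ms|<\ell^f-1$. This forces $s=0$, which is absurd. The claim follows.

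Hence $u$ splits completely in $L$ and $G_{F_u}$ fixes each block, a contradiction. So $H$ is primitive.

Inertia at $u'$ provides an element of $H$ which is a scalar multiple of a pseudo-reflection $x$ of order $t$. Let $H_1$ be the group generated by the $H$-conjugates of $x$. It acts isotypically, by Clifford theory. It thus acts irreducibly, since $x$ has a simple eigenvalue. Its derived group $H_0$ is a normal subgroup of $H$, and is described by Wagner's theorem. Finally, ${\rm Fr}(x)$ is a scalar multiple of $x$. So $t$ divides $q-1$ or $q+1$, and $q\geqslant q_0$.
\end{proof}

\subsection{}

The next two lemmas will allow us to add markers.

\begin{lemm}\label{steinberg}
Suppose that some component of $\pi\in\Aa(F)$ is a twist of the Steinberg representation. Then the Zariski closure of the image of $\rho_{\pi,\iota}$ contains $\SL_n$ for all $\iota$. Moreover, there is a number field such that $\rb_{\pi,\iota}$ has large image whenever $\ell$ splits completely in this field and lies outside a set of density $0$.
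\end{lemm}

\begin{proof}
The neutral component of the Zariski closure is reductive and contains a regular unipotent element, so it acts irreducibly. Its derived group is then either $\SL_n$ or contained in an orthogonal group (\cite{Ka1} 11.6). In the second case, the ordered Hodge--Tate numbers satisfy $a_1+a_n=a_2+a_{n-1}$. Adding the same $k-2$ other numbers to both sides contradicts $k$-regularity.

The $\rho_{\pi,\iota}$ are defined over the completions of a number field (\cite{BLGGT} Lemma 5.3.1). By Larsen's theorem (\cite{La} Theorem 3.17), if $\ell$ splits completely in this field and avoids a set of density $0$, the image of $\rho_{\pi,\iota}$ lies between $\SL_n(\ZZ_\ell)$ and $\GL_n(\ZZ_\ell)$ up to conjugacy.
\end{proof}

\begin{lemm}\label{addmarker}
Let $t>\max(nh+1,q_0)$ be a prime which is unramified in $F$ and congruent to $1$ mod $n^2$. Let $\rb_1,\rb_2:G_F\to\GL_n(\overline\FF_t)$ have large images. There is a marker $(t,u,u',\theta,\psi)$, with $q_u$ and $q_{u'}$ as large as we wish, such that each $\rb_i$ has local lifts at $u$ and $u'$ with finite image and with the inertial types of the marker.
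\end{lemm}

\begin{proof}
Let $L_0$ be the compositum of the fields of $\Ll$. It is Galois over $F$, of degree prime to $t$, and unramified at $t$. Let $S_i\subset\PGL_n(\overline\FF_t)$ be the simple image of the group $H_0$ attached to $\rb_i$. The quotient of the projective image of $\rb_i$ by $S_i$ is cyclic of order dividing $n$.

Let $g_1$ be the $n$th power of an element of $G_{L_0}$ whose image under $\overline\varepsilon$ has order $n^2$. Then $\overline\varepsilon(g_1)$ has order $n$, and the projective image $y$ of $g_1$ under $\rb_1\times\rb_2$ lies in $S_1\times S_2$. Let $H'$ be the derived group of the projective image of $G_{L_0(\zeta_t)}$. It is contained in $S_1\times S_2$. It surjects onto both factors, since they are generated by elements of order $t$.

By Goursat's lemma, $H'$ is either $S_1\times S_2$ or the graph of an isomorphism. In both cases it contains $y$, because $y$ normalizes it. Say that an element of $\PGL_n$ is \emph{cyclic} if its eigenvalues form a coset of $\mu_n$. The permutation matrix of an $n$-cycle gives a cyclic element of $S_i$. An isomorphism $S_1\to S_2$ is a composite of a conjugation, a field automorphism and possibly the inverse transpose, so it preserves cyclic elements. There is thus a $g\in g_1G_{L_0(\zeta_t)}$ such that both $\rb_i(g)$ are cyclic.

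By Chebotarev's theorem, choose a place $u$ of degree $1$ whose Frobenius acts as $g$ on $L_0(\zeta_t)$, $\rb_1$ and $\rb_2$. At $u$, the representation $\rb_i$ is induced from an unramified character of the unramified extension of degree $n$. Lift this character to a character of finite order equal to $\theta$ on inertia, and induce. For $u'$, take a place of degree $1$ at which $\rb_1$, $\rb_2$ and $\overline\varepsilon$ are trivial, and use a sum of characters of order $t$.
\end{proof}

\begin{prop}\label{reduction}
To prove Theorem \ref{RIGID}, we may assume that
\begin{enumerate}
\item $F/F^+$ and the central character are unramified at all finite places,
\item $\pi_1$ and $\pi_2$ are mild, and both carry two markers $(t_j,u_j,u'_j,\theta_j,\psi_j)$, $j=1,2$, which have no prime in common,
\item $\pi_1$ and $\pi_2$ are unramified outside the places $u_j,u'_j$ and their conjugates.
\end{enumerate}
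\end{prop}

\begin{proof}
By \cite{BLGGT} Proposition 5.3.2, for $\ell$ in a set of density $1$, an irreducible member of a regular compatible system is residually irreducible on $G_{F(\zeta_\ell)}$. Hence there is a good prime $\ell_i$ for $\pi_i$ at which $\wedge\rb_{\pi_i,\iota}$ has this property. After a solvable CM extension which preserves it and keeps $\ell_i$ good, we may assume that $F/F^+$ is unramified, and split at the places above $\ell_1\ell_2$ and at the ramified places of $\pi_1,\pi_2$.

Choose a place of degree $1$ at which $\rb_{\pi_i,\iota}$ and $\overline\varepsilon$ are trivial. Apply Proposition \ref{change} with a Steinberg lift at this place, keeping the local representations at the ramified places. We may thus assume that Lemma \ref{steinberg} applies to $\pi_1$ and $\pi_2$.

Choose a big prime $t_1\equiv1$ mod $n^2$, split completely in $F$, at which both residual images are large. After a solvable CM extension in which $t_1$ splits completely, we may assume that the two residual representations are unramified away from $t_1$, and that the central character is unramified. The field $F$ is now fixed. Lemma \ref{addmarker} and Proposition \ref{change} replace $\pi_1,\pi_2$ by mild representations which carry a first marker and are unramified elsewhere.

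Finally, choose a bigger prime $t_2\equiv1$ mod $n^2$ which splits completely in $F$. The residual images at $t_2$ are large by Proposition \ref{large}. We add a second marker in the same way, keeping the local representations at $u_1$ and $u'_1$.
\end{proof}

\section{Local deformation rings}\label{S4}

In this section, we prove the two local results which control the denominators of our projector.

\subsection{}

Let $\mathcal O$ be the ring of integers of a large enough $\ell$-adic field. For each place $w$ of $F$ above $\ell$, fix Hodge--Tate numbers and an inertial type over $\mathcal O$. Let $\mathcal O'/\mathcal O$ be a finite unramified extension, and $x=(\rb_w)_{w\mid\ell}$ be a family of $n$-dimensional local representations over its residue field. We write $R_x$ for the completed tensor product over $\mathcal O'$ of the corresponding potentially crystalline lifting rings. It is flat over $\mathcal O$, and $R_x[1/\ell]$ is regular \cite{Ki}.

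\begin{lemm}\label{uniform}
There is an integer $m$, independent of $\mathcal O'$ and $x$, such that every idempotent of $R_x[1/\ell]$ lies in $\ell^{-m}R_x$.
\end{lemm}

\begin{proof}
By \cite{EG} Proposition 4.8.10 and Theorem 4.8.12, the non-zero $R_x$ are versal rings, at its finite type points, of an $\ell$-adic formal algebraic stack $\mathcal X$ of finite type over $\mathcal O$. This stack is the product over $w$ of the potentially crystalline stacks. Choose a smooth surjection ${\rm Spf}\,A\to\mathcal X$, with $A$ topologically of finite type over $\mathcal O$.

We may enlarge $\mathcal O'$, so we may assume that $x$ lifts to a point of $A$. Let $B$ be the completion of $A\otimes_{\mathcal O}\mathcal O'$ at this point. As $B$ and $R_x$ are both versal at $x$, there is a ring $C$ which is a power series ring in finitely many variables over each of them. In particular $B$ is reduced and $\mathcal O$-flat. Every maximal ideal of $A$ occurs in this way, so $A$ is reduced and $\mathcal O$-flat.

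The ring $A$ is excellent \cite{Va}. Its integral closure $A^+$ in $A[1/\ell]$ is thus finite, and $\ell^mA^+\subset A$ for some $m$. The morphism $A\to C$ is regular, so the integral closure of $C$ in $C[1/\ell]$ is $A^+\otimes_AC$ (EGA IV 6.14.4). An idempotent of $R_x[1/\ell]$ therefore lies in $\ell^{-m}C$, and hence in $\ell^{-m}R_x$.
\end{proof}

\subsection{}

Let $\widetilde\varepsilon$ be the Teichm\"uller lift of the mod $p$ cyclotomic character. We use the following case of \cite{LLLM} Theorem 7.3.2. Given $n$ distinct Hodge--Tate numbers, there is a non-zero polynomial $\Phi\in\ZZ[X_1,\dots,X_n]$ with the following property. Let $p$ be a prime and $a_1>\dots>a_n$ be integers such that $a_1-a_n<p$ and $\Phi(a)\not\equiv0$ mod $p$. Then, for any semi-simple $\overline\sigma:G_{\QQ_p}\to\GL_n(\FF)$ over a large enough finite field, the potentially crystalline lifting ring of $\overline\sigma$ over $W(\FF)$, of this weight and of type $\bigoplus\widetilde\varepsilon^{\,a_i}$, is zero or a domain.

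\begin{lemm}\label{generic}
Fix a finite set of regular weights in $\ZZ^n$. There are distinct integers $b_1,\dots,b_n$ with sum $0$ such that the following holds for every large prime $r$, and every prime $p\equiv1$ mod $r$ which is large in terms of $r$.

Let $\xi$ be a character of $I_{\QQ_p}$ of order $r$. Let $\sigma,\sigma'$ be potentially crystalline representations of $G_{\QQ_p}$ of type $\bigoplus\xi^{b_i}$, with the same weight, taken in our set, and with the same semi-simplified reduction. Then, for any finite field $\FF$ of characteristic $p$, there is an $\alpha\in\Gal(\overline\QQ_p/\QQ_p)$ fixing $W(\FF)$ such that $\sigma$ and $\alpha\circ\sigma'$ potentially connect.
\end{lemm}

\begin{proof}
Take a polynomial $\Phi$ which works for all our weights. Twisting by powers of $\widetilde\varepsilon$ allows us to replace it by $\Phi(X_1-X_n+a,\dots,X_n-X_n+a)$, which is non-zero for a suitable integer $a$. Multiplying this by its transforms under permutations, we may assume that $\Phi$ is symmetric and depends only on the differences $X_i-X_j$.

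Its homogeneous part $\Phi_0$ of top degree $d$ is then non-zero on the hyperplane $\sum X_i=0$. Choose $b$ in this hyperplane, with distinct integer coordinates, such that $\Phi_0(b)\neq0$. Let $r$ be a prime dividing neither $\Phi_0(b)$ nor any $b_i-b_j$.

Write $\xi=\widetilde\varepsilon^{\,s(p-1)/r}$ with $s$ prime to $r$, and let $b'_i\in[0,r)$ be congruent to $sb_i$. The exponents of the type are $a_i=(p-1)b'_i/r$, and $r^d\Phi(a)$ is congruent mod $p$ to the integer $r^d\Phi(-b'/r)$. This integer is congruent to $(-s)^d\Phi_0(b)$ mod $r$, so it is not zero. It takes finitely many values for a given $r$, so it is prime to $p$ for $p$ large.

Over $\overline\ZZ_p$, we may choose lattices in $\sigma$ and $\sigma'$ with the same semi-simple reduction. After enlarging $\FF$, they define two points of a lifting ring over $W(\FF)$, which is a domain. The geometric components of its generic fibre are permuted transitively by the automorphisms fixing $W(\FF)$. This gives $\alpha$.
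\end{proof}

\section{Sparse endomorphisms of automorphic forms}\label{S5}

This section is independent of the previous ones. Its purpose is to prove Theorem \ref{sparse}.

\subsection{}

Suppose that $F/F^+$ is unramified at all finite places. Let $G$ be the unitary group of the form $\sum x_ix_i^c$ in $n$ variables over $\mathcal O_{F^+}$, and $Z$ be its centre. At a place $v$ which splits in $F$, we choose a place of $F$ above $v$ and identify $G$ with $\GL_n$. Set
\[
\GG=G(\AA_f),\qquad\Gamma=G(F^+)/Z(F^+)\subset\PGL_n(F),
\]
where $\AA_f$ is the ring of finite ad\`eles of $F^+$. For a finite set $\Sigma$ of finite places, we write $\GG=\GG_\Sigma\times\GG^\Sigma$. The group $G$ is a rational variety, so $G(F^+)$ is dense in $\GG_\Sigma$. We fix:
\begin{itemize}
\item a non-empty finite set $S$ of finite places, and a group $K=Z(\AA_f)\prod K_v$ such that $\Gamma$ acts freely on $\GG/K$, where $K_v$ is compact open and equal to $G(\mathcal O_v)$ for $v\notin S$,
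\item a finite-dimensional smooth representation $U$ of $K$ over a field $\FF$, trivial on $Z(F^+)$ and on $K_v$ for $v\notin S$,
\item an infinite set $\Vv$ of places outside $S$ which split in $F$ and whose residue fields $k_v$ are prime fields.
\end{itemize}

For an open subgroup $J$ of $K$ containing $Z(\AA_f)$, let $\M(J)$ be the space of functions $f:G(F^+)\backslash\GG\to U$ such that $f(x\kappa)=\kappa^{-1}f(x)$ for $\kappa\in J$. It is a direct sum of copies of $U$ indexed by the finite set $G(F^+)\backslash\GG/J$, so its endomorphisms are block matrices. We say that such a matrix is \emph{$B$-sparse} if each row and each column has at most $B$ non-zero blocks.

Let $\Hh(K,U)$ be the Hecke algebra of functions $\varphi:\GG\to\End(U)$ which are supported on finitely many double cosets and satisfy $\varphi(\kappa g\kappa')=\kappa\varphi(g)\kappa'$. It acts on $\M(K)$ by $\varphi f(x)=\sum_{g\in\GG/K}\varphi(g)f(xg)$. Let $\Hh_S$ be the subalgebra of functions supported in $\GG_SK$.

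A \emph{parahoric level} is a group obtained from $K$ by replacing $K_v$ with a standard parahoric subgroup at finitely many $v\in\Vv$. For a finite set $Q\subset\Vv$, we write $I_Q$ for the level which is Iwahori at the places of $Q$. Let $\Bb$ be the algebra of endomorphisms $A$ of $\bigcup_Q\M(I_Q)$ such that:
\begin{enumerate}
\item[(S1)] $A$ preserves $\M(J)$ for every parahoric level $J$,
\item[(S2)] for some $B$, the restriction of $A$ to every $\M(I_Q)$ is $B$-sparse,
\item[(S3)] for $v\notin S$, $A$ commutes on $K_v$-fixed vectors with the spherical Hecke algebra at $v$.
\end{enumerate}
The elements of $\Hh_S$ act through $\Bb$.

\begin{theo}\label{sparse}
There is an algebra homomorphism $A\mapsto\varphi_A$ from $\Bb$ to $\Hh(K,U)$, inducing the identity on $\Hh_S$, such that $A$ and $\varphi_A$ have the same action on $\M(K)$.
\end{theo}

\subsection{}

Choose representatives $x_1,\dots,x_m$ of $G(F^+)\backslash\GG/K$ which are trivial at almost all places. After removing finitely many places from $\Vv$, they are trivial on $\Vv$. Let $X_v$ be the set of complete flags in $k_v^n$, and let $C$ be the space of locally constant $\FF$-valued functions on $X=\prod_{v\in\Vv}X_v$. As $\Gamma$ acts freely, the functions $f_i(\kappa)=f(x_i\kappa)$, for $\kappa\in\prod_{v\in\Vv}K_v$, identify $\bigcup_Q\M(I_Q)$ with $(C\otimes U)^m$.

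For a finite set $T\subset\Vv$, let $C^T\subset C$ be the space of functions which do not depend on the coordinates in $T$. The group $\Pp^T=\prod_{v\in\Vv\smallsetminus T}\PGL_n(k_v)$ acts on it. We call an operator \emph{elementary} if, for some $T$, it acts on $(C^T\otimes U)^m$ by a matrix with entries in the group algebra $\End(U)[\Pp^T]$.

\begin{lemm}\label{elementary}
Every $A\in\Bb$ is elementary.
\end{lemm}

\begin{proof}
Choose a basis of $U$, and let $b\in\End(C)$ be an entry of $A$. By (S1), it preserves the functions on $X_Q=\prod_{v\in Q}X_v$, on which it acts by a $B$-sparse matrix $b_Q$. If $Q\subset Q'$, the row of $b_Q$ at a point is the push-forward of the row of $b_{Q'}$ at any point above it.

Among all rows of all the $b_Q$, choose one with the largest number $s$ of non-zero entries. Say that it is the row of $z_0\in X_T$, with entries $c_1,\dots,c_s$ in the columns $z_1,\dots,z_s$. Let $Q$ be disjoint from $T$, and $x\in X_Q$. The row of $(z_0,x)$ has a non-zero entry above each $z_j$. By maximality, it has exactly one, equal to $c_j$, in a column $(z_j,g_{j,Q}(x))$, and it has no other non-zero entry. Compatibility with push-forward shows that $g_{j,Q}$ is a product of maps $g_{j,v}:X_v\to X_v$ which do not depend on $Q$.

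By the bound on columns, the fibres of $g_{j,Q}$ have at most $B$ elements. Hence $g_{j,v}$ is bijective for all $v$ outside a finite set $T'\supset T$. Let us apply (S1) to the characteristic function of $\{z_j\}\times Y$, where $Y$ is the set of flags through a given subspace of $k_v^n$. We find that the $i$th space of the flag $g_{j,v}(x)$ depends only on the $i$th space of $x$. For $v\notin T'$, the map $g_{j,v}$ thus induces bijections of all Grassmannians which preserve incidence. Since $n\geqslant3$ and $k_v$ is a prime field, the fundamental theorem of projective geometry gives $g_{j,v}\in\PGL_n(k_v)$.

For $f\in C^{T'}$, the function $bf$ lies in $C^{T'}$, so it can be computed at points above $z_0$. We get $bf(x)=\sum_jc_jf(g_jx)$, with $g_j=(g_{j,v})_v\in\Pp^{T'}$.
\end{proof}

\subsection{}

Let $\Omega$ be the quotient of $\prod_{v\in\Vv}k_v$ by a maximal ideal containing $\bigoplus k_v$. A non-zero element of $F$ is a unit at almost all places, so the field $\Omega$ contains $F$. Set $\Gg=\PGL_n(\Omega)$. It contains $\Gamma$ and receives compatible homomorphisms from the $\Pp^T$.

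If $\sum c_jg_j\in\FF[\Pp^T]$ acts by zero on $C^T$, then its image in $\FF[\Gg]$ is zero. Indeed, after enlarging $T$, any two of the $g_j$ either are equal or differ at infinitely many places. Using a different place for each pair, we find a point $x$ such that distinct $g_j$ give distinct points $g_j^{-1}x$. Evaluation at $x$ then proves the claim.

An elementary operator $A$ therefore has a well-defined \emph{symbol}
\[
\widetilde A=\Big(\sum_{g\in\Gg}a_{ij}(g)\,g\Big)_{i,j}\in{\rm M}_m(\End(U)[\Gg]).
\]
It is additive and multiplicative in $A$. The augmentation of $\widetilde A$ is the action of $A$ on constant functions, that is, on $\M(K)$.

Any $\varphi\in\Hh(K,U)$ acts on $(C^T\otimes U)^m$ for $T$ large, by
\[
(\varphi f)_i(x)=\sum_j\sum_{\gamma\in\Gamma}\varphi(x_i^{-1}\gamma x_j)f_j(\gamma^{-1}x).
\]
It is thus elementary, and its symbol has coefficients $\varphi(x_i^{-1}\gamma x_j)$. In particular $\varphi\mapsto\widetilde\varphi$ is an injective algebra homomorphism. To prove Theorem \ref{sparse}, it remains to show that its image contains $\widetilde A$ for all $A\in\Bb$.

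\subsection{}

Fix $A\in\Bb$. For $g\in\Gg$, define a kernel $a_g:\GG\times\GG\to\End(U)$ by
\[
a_g(\gamma x_i\kappa,\gamma'x_j\kappa')=\kappa^{-1}a_{ij}(\gamma^{-1}g\gamma')\kappa',
\qquad\gamma,\gamma'\in G(F^+),\quad\kappa,\kappa'\in K.
\]
Each of its rows and columns has finite support mod $K$.

Given a finite set $\Sigma\supset S$ and $y\in\GG^\Sigma$, let $\varphi_y\in\Hh(K,U)$ be the function supported on $Ky^{-1}K$ with value $1$ at $y^{-1}$. By (S3), the symbols of $A$ and $\varphi_y$ commute. Comparing coefficients gives, for all $g\in\Gg$ and $x,x'\in\GG$,
\begin{equation}\label{commute}
\sum_{z\in\GG/K}\varphi_y(x^{-1}z)\,a_g(z,x')=\sum_{z\in\GG/K}a_g(x,z)\,\varphi_y(z^{-1}x').
\end{equation}

\begin{lemm}\label{support}
If $a_g\neq0$, then $g\in\Gamma$.
\end{lemm}

\begin{proof}
Set $H=\Gamma\cap g\Gamma g^{-1}$. The element $\gamma^{-1}g\gamma'$ determines the coset $H\gamma$, and $\widetilde A$ has finite support. So there is a finite union $Y$ of cosets of $K$ such that all non-zero rows of $a_g$ are indexed by elements of $HY$.

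Choose $x,x'$ with $a_g(x,x')\neq0$. Choose $\Sigma\supset S$ such that the column of $x'$ is supported in $\GG_\Sigma K$. We may assume that $x\in\GG_\Sigma$. For $y\in\GG^\Sigma$, evaluate \eqref{commute} at $(xy,x')$. On the left hand side only $z=x$ contributes, and we obtain $a_g(x,x')$. Hence the row of $xy$ is not zero. This proves that $x\GG^\Sigma K\subset HY$.

Let $\Gamma_x$ be the stabilizer of $x\GG^\Sigma K$ in $\Gamma$. As $\Gamma_xx\subset HY$ and $\Gamma$ acts freely on $\GG/K$, the group $H\cap\Gamma_x$ has finite index in $\Gamma_x$. By weak approximation, $\Gamma_x$ is Zariski dense in $\PGL_n$. So $H$ is Zariski dense as well.

For $\gamma\in H$, put $\gamma'=g^{-1}\gamma g\in\Gamma$. The equations $\gamma g=g\gamma'$, for $\gamma\in H$, are defined over $F$. By density, $g$ is their only solution over any extension of $\Omega$. Hence $g\in\PGL_n(F)$. The involution $g\mapsto{}^{\rm t}(g^c)^{-1}$ of $\PGL_n(F)$ fixes $\Gamma$ pointwise, so it fixes $g$, by uniqueness.

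A lift of $g$ to $\GL_n(F)$ is therefore a unitary similitude. Its factor $\nu\in F^+$ satisfies $\nu^n={\rm N}_{F/F^+}(\det g)$. As $n$ is odd, $\nu$ is a norm, and $g\in\Gamma$.
\end{proof}

Thus $\widetilde A$ is determined by the kernel $a=a_1$, which is invariant under the diagonal action of $G(F^+)$. There is a finite set $\Sigma\supset S$ such that $x^{-1}x'\in\GG_\Sigma K$ on the support of $a$. For $x,x'\in\GG_\Sigma$ and $y\in\GG^\Sigma$, the identity \eqref{commute} at $(xy,x')$ reads
\[
a(x,x')=a(xy,x'y).
\]
The restriction of $a$ to $\GG_\Sigma\times\GG_\Sigma$ is therefore invariant under the image of $G(F^+)$ in $\GG_\Sigma$. It is locally constant, so it is invariant under $\GG_\Sigma$ by weak approximation. It follows that $a(x,x')=\varphi_A(x^{-1}x')$ on $\GG\times\GG$, for some $\varphi_A\in\Hh(K,U)$. Then $\widetilde A$ is the symbol of $\varphi_A$, and Theorem \ref{sparse} is proved.

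\section{Congruences between types}\label{S6}

In this section, we prove Theorem \ref{RIGID}. We work under the assumptions of Proposition \ref{reduction}, with the group $G$ of Section \ref{S5}. A split place of $F^+$ is identified with the chosen place of $F$ above it.

\subsection{}\label{types}

We first describe the types. At $u_j$, the components of $\pi_1$ and $\pi_2$ are supercuspidal of depth zero, and are unramified twists of each other. They contain a representation of $K^0_{u_j}=\GL_n(\mathcal O_{u_j})$ inflated from a cuspidal representation, which characterizes their inertial class.

At $u'_j$, let $K^0_{u'_j}$ be the standard parahoric subgroup with Levi factor $\GL_1\times\GL_{n-1}$, with the character $(a,g)\mapsto\psi_j(a^{1-n}\det g)$. Since $\psi_j^n\neq1$, this pair is a cover of the corresponding pair in the Levi subgroup, and the two Hecke algebras are isomorphic (\cite{BK} \S7, and \cite{Vi1} II for coefficients of positive characteristic). An irreducible representation contains this character if and only if its parameter has zero monodromy and the inertial type of the marker.

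At the other places, set $K^0_v=G(\mathcal O_v)$. The central character of $\pi_i$ has the form $z\mapsto\omega(z/z^c)$ for an automorphic character $\omega$ of $Z$. Let $\tau$ be the representation of $K^0=Z(\AA_f)\prod K^0_v$ whose dual is the product of $\omega$ and of our four types. Let $W$ be the irreducible algebraic representation of ${\rm Res}_{F^+/\QQ}G$ whose dual corresponds to the weight of $\pi_i$.

We use Labesse's base change (\cite{Lab} Corollaire 5.3, Th\'eor\`emes 5.4 and 5.9), as in \cite{MS}. An automorphic representation of $G$ which is supercuspidal at $u_1$ has a cuspidal base change to $\GL_n(\AA_F)$, compatible at the archimedean, split and unramified places. Conversely, $\pi_1$ and $\pi_2$ are base changes of representations with archimedean component $W^\vee$ which contain $\tau^\vee$.

Let $K\subset K^0$ be obtained by replacing $K^0_{u_1}$ with its first congruence subgroup. Its image in $\PGL_n(F_{u_1})$ is torsion-free. The stabilizers of $\Gamma$ on $\GG/K$ are finite, hence trivial.

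\subsection{}

Let $b$ be given by Lemma \ref{generic} for the Hodge--Tate numbers of $\pi_i$ at the various embeddings. Fix a prime $r$ to which this lemma applies, which is good for $\pi_i$ and splits completely in $F$. We take it larger than the $t_j$ and the orders of the finite groups $\GL_n(\FF_{q_{u_j}})$, $\GL_n(\FF_{q_{u'_j}})$, and so large that $W$ is irreducible mod $r$.

For each large prime $p\equiv1$ mod $r$ which splits completely in $F$, choose one place of $F^+$ above $p$. Let $\Vv$ be the set of these places. We take $p$ so large that Lemma \ref{generic} applies and these places are $r$-admissible. For $v\in\Vv$, choose a character $\xi_v$ of $k_v^\times$ of order $r$, and let $\chi_v=\bigotimes_i\xi_v^{b_i}$, a character of the Iwahori subgroup. For a finite set $Q\subset\Vv$, the product of the $\chi_v$ defines a character $\chi_Q$ of $I_Q$ which is trivial on $Z(\AA_f)$. Let $J_Q$ be its kernel.

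Let $E\subset\CC$ be a CM field which contains $\zeta_r$, the $\zeta_{t_j}$ and the conjugates of $F$, and over which $W$ and $\tau$ are defined. The space $W\otimes\tau$ has a totally positive Hermitian form invariant under $G(F^+)\times K^0$. For $J$ a parahoric level or one of the $J_Q$, set
\[
\A(J)=\{f:\GG\to W\otimes\tau\ \mid\ f(\gamma g\kappa)=(\gamma\otimes\tau(\kappa)^{-1})f(g)\ \text{ for }\gamma\in G(F^+),\ \kappa\in J\}.
\]
The space $\A(J_Q)$ is the sum of the eigenspaces $\A(I_Q,\chi_Q^s)$ of $I_Q/J_Q$.

Choose an $\mathcal O_E$-lattice $\Lambda$ in $W\otimes\tau$ such that, for each place $\lambda\mid\ell$ of $E$, the completion $\Lambda_\lambda$ is stable under the action $\kappa\mapsto\kappa_\ell\otimes\tau(\kappa)$ of $K^0$. (The centre acts through the compact group $Z(F^+)\backslash Z(\AA_f)$, hence by units.) A form $f$ is \emph{$\lambda$-integral} if $g_\ell^{-1}f(g)\in\Lambda_\lambda$ for all $g$, and \emph{integral} if this holds for all $\lambda$.

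Fix a place $\mathfrak r$ of $E$ above $r$, and set $U=\Lambda_{\mathfrak r}\otimes\overline\FF_r$. Let $S$ consist of the $u_j$, the $u'_j$ and the places above $r$. We are in the setting of Section \ref{S5}. Since $\Gamma$ acts freely, the $\mathfrak r$-integral forms of $\A(J)$ reduce to $\M(J)$. Since $\chi_Q\equiv1$ mod $\mathfrak r$, we also have the congruence on which the proof rests:
\begin{equation}\label{congruence}
\text{\emph{for every $s$, the reduction of $\A(I_Q,\chi_Q^s)$ is the subspace $\M(I_Q)$ of $\M(J_Q)$.}}
\end{equation}
This identification respects supports.

\subsection{}

Let $\eta$ be the idempotent given by averaging over $K^0/K$. Its denominator is independent of $Q$ and prime to $r$. Every automorphic representation which contributes to $\eta\A(J)\otimes_E\CC$ has a base change $\pi\in\Aa(F)$. Let $e$ be the endomorphism of $\A(J)\otimes_E\CC$ which is zero on the kernel of $\eta$ and which, on the image of $\eta$, is the projector onto the part where $\pi$ transfers.

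It is an orthogonal projector. It is compatible with change of $J$ and commutes with the spherical Hecke operators.

The Hecke eigenvalues at almost all split places determine $\pi$. So, on the image of $\eta$, the operator $e$ lies in the complex algebra generated by these Hecke operators. If the eigenvalues of $\pi'$ are the images of those of $\pi$ under $\alpha\in{\rm Aut}(\CC/E)$, then $\rho_{\pi',\alpha\iota}\simeq\rho_{\pi,\iota}$, so $\pi'$ transfers if and only if $\pi$ does. It follows that $e$ is defined over $E$.

\begin{prop}\label{denominator}
\begin{enumerate}
\item There is an integer $D\geqslant1$ such that, for all $Q$, the operator $De$ preserves the integral forms of $\A(I_Q,\chi_Q)$.
\item For all $Q$, the operator $e$ preserves the $\mathfrak r$-integral forms of $\A(J_Q)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may work on the image of $\eta$. Let $\pi$ contribute to $\eta\A(I_Q,\chi_Q)$. At $v\in Q$, its parameter is a sum of characters with distinct restrictions $\xi_v^{b_i}$ to inertia. So $\pi$ is mild, and it carries both markers. By Proposition \ref{large}, \emph{all} its residual representations have large image.

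Fix a place $\lambda\mid\ell$ of $E$, with ring of integers $\mathcal O\subset E_\lambda$. Let $\mathbb T$ be the $\mathcal O$-algebra of endomorphisms of $\eta\A(I_Q,\chi_Q)\otimes E_\lambda$ generated by the Hecke operators at the split places which are outside $S\cup Q$ and prime to $\ell$. It is finite, flat and reduced, it preserves $\lambda$-integral forms, and $e\in\mathbb T[1/\ell]$. Let $\mathfrak m$ be a maximal ideal of $\mathbb T$. The $\qlb$-points of $\mathbb T_{\mathfrak m}$ over a fixed embedding of its residue field give Galois representations with the same reduction. We distinguish three cases.

\emph{Case 1: $\ell$ is good for $\pi_1$ and does not lie under $Q$.} By Proposition \ref{propagate}(1), the function $e$ is constant on these points. Thus $e\in\mathbb T$.

\emph{Case 2: $\ell$ lies under a place $v\in Q$.} Let $\rho,\rho'$ come from two such points, and let $\FF$ be a finite field of definition of their reduction. By Lemma \ref{generic}, there is an $\alpha$ fixing $W(\FF)$ such that $\rho$ and $\alpha\circ\rho'$ potentially connect at $v$. By duality, they also do so at the conjugate place. The other places of $F$ above $\ell$ have completion $\QQ_\ell$, and there $\rho$ and $\alpha\circ\rho'$ are crystalline of the same small weight. They connect by Paragraph \ref{connect}. Since composing with $\alpha$ only changes $\iota$, Proposition \ref{propagate}(2) applies. Again $e\in\mathbb T$.

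\emph{Case 3: $\ell$ is one of the remaining primes.} These primes form a finite set which does not depend on $Q$. The weights and inertial types above $\ell$ do not depend on $Q$ either. By \cite{Cy}, there is a representation $G_F\to\GL_n(\mathbb T_{\mathfrak m})$ interpolating the representations attached to the points of $\mathbb T_{\mathfrak m}$. Let $\mathcal O'\subset\mathbb T_{\mathfrak m}$ be the unramified extension of $\mathcal O$ with the same residue field. As $\mathbb T_{\mathfrak m}$ is flat and reduced, restriction to the decomposition groups above $\ell$ gives an $\mathcal O'$-algebra homomorphism $R_x\to\mathbb T_{\mathfrak m}$, with $R_x$ as in Lemma \ref{uniform}.

Suppose that two points $\rho,\rho'$ map to the same connected component of the regular scheme ${\rm Spec}\,R_x[1/\ell]$. For some $\alpha$ fixing $\mathcal O'$, the points $\rho$ and $\alpha\circ\rho'$ map to the same geometric component, so they connect at all places above $\ell$. By Proposition \ref{propagate}(2), $e$ takes the same value at $\rho$ and $\rho'$. Hence the component of $e$ in $\mathbb T_{\mathfrak m}[1/\ell]$ is the image of an idempotent of $R_x[1/\ell]$. Lemma \ref{uniform} gives $\ell^me\in\mathbb T$, with $m$ independent of $Q$. This proves (1).

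For (2), form the Hecke algebra at $\mathfrak r$ of $\eta\A(J_Q)$. By \eqref{congruence}, each of its maximal ideals occurs in $\eta\A(I_Q,\chi_Q)$, so the associated residual representation has large image. The prime $r$ is good, and Proposition \ref{propagate}(1) has no hypothesis away from $r$. The argument of Case 1 thus applies.
\end{proof}

\begin{prop}\label{bounded}
There is an integer $B$ such that $e$ is $B$-sparse on $\A(I_Q,\chi_Q)$ for all $Q$.
\end{prop}

\begin{proof}
Represent $G(F^+)\backslash\GG/I_Q$ by elements $x_i\kappa$, with $\kappa\in\prod_{v\in Q}K_v$. Evaluation at these elements identifies the lattice of integral forms with an orthogonal sum of lattices. Each summand is one of the $m$ lattices
\[
\Lambda_i=\{z\in W\otimes\tau\ \mid\ x_{i,\ell}^{-1}z\in\Lambda_\lambda\text{ for all }\lambda\}.
\]
Give them the Euclidean norm defined by the trace to $\QQ$ of the Hermitian form. The operator $e$ is self-adjoint for the $E$-valued form, so it is an orthogonal projector for this norm.

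Let $\delta>0$ be a lower bound for the lengths of the non-zero vectors of the $\Lambda_i$. Choose $\ZZ$-bases of the $\Lambda_i$, and let $\beta$ bound the lengths of their elements. If $z$ is a basis vector of one summand, then $Dez$ is integral and has length at most $D\beta$. It thus has at most $(D\beta/\delta)^2$ non-zero components. So each column of $e$ has at most ${\rm rank}_\ZZ(\Lambda)(D\beta/\delta)^2$ non-zero blocks. The same holds for rows, by self-adjointness.
\end{proof}

\subsection{}

By Proposition \ref{denominator}(2), the operator $e$ has a reduction $\overline e$ on $\M(J_Q)$. Its restriction to $\M(I_Q)$ can be computed in two ways, by \eqref{congruence}.

With $s=1$, Proposition \ref{bounded} shows that it is $B$-sparse. With $s=0$, it is the reduction of $e$ on $\A(I_Q)$. These restrictions are therefore compatible as $Q$ varies, and satisfy (S1) and (S3). Hence $\overline e\in\Bb$.

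We have $\overline e^{\,2}=\overline e=\eta\overline e\eta$, with $\eta\in\Hh_S$. By Theorem \ref{sparse}, the operator $\overline e$ acts on $\M(K)$ as an idempotent of
\[
\eta\Hh(K,U)\eta\simeq\Hh(K^0,U).
\]

\begin{lemm}
The algebra $\Hh(K^0,U)$ is a commutative domain.
\end{lemm}

\begin{proof}
It is a restricted tensor product over $\overline\FF_r$ of local Hecke algebras with fixed central characters. It suffices to see that each of them is a commutative domain.

At an inert place, the Satake transform embeds it in the group algebra of a lattice \cite{HV}. At a split place outside $S$, it is a polynomial ring in $n-1$ variables. The same is true above $r$ by \cite{Hz}, since $W$ is irreducible mod $r$. At $u_j$ it is $\overline\FF_r$, because the cuspidal type is intertwined only by $Z(F^+_{u_j})K^0_{u_j}$. At $u'_j$ it is the spherical algebra of $\GL_1\times\GL_{n-1}$ with the character of $Z$ fixed, by Paragraph \ref{types}. This is $\overline\FF_r[X^{\pm1},Y_1,\dots,Y_{n-2}]$.
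\end{proof}

Thus $\overline e$ is $0$ or $\eta$ on $\M(K)$. Reduction preserves the rank of an idempotent, so $e$ is $0$ or $\eta$ on $\A(K)$. As $\pi_1$ and $\pi_2$ both contribute to $\eta\A(K)$, either both transfer or neither does. This proves Theorem \ref{RIGID}.

\section{Proof of the main theorem}\label{S7}

In this section, $k=2$ and $n$ is a power of an odd prime $p$. We write ${\rm Aff}=\FF_n\rtimes\FF_n^\times$.

\subsection{}

The descent in the next lemma is a simple case of an argument of Harris \cite{Ha}.

\begin{lemm}\label{monomial}
Let $M/F$ be a Galois CM extension with group $\Delta$, where $\FF_n\subset\Delta\subset{\rm Aff}$, and let $L$ be the fixed field of the stabilizer of $0$. Let $\chi$ be an algebraic character of $G_L$, and set $\rho=\Ind_L^F\chi$. Assume that $\rho^c\simeq\rho^\vee$ and that $\wedge^2\rho$ has regular weight. Then $\rho$ and all irreducible components of $\wedge^2\rho$ are automorphic. If $\Delta={\rm Aff}$, then $\wedge^2\rho$ is irreducible.
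\end{lemm}

\begin{proof}
The group $G_M$ acts on a basis $(z_a)_{a\in\FF_n}$ by characters $\chi_a$. By regularity, the $\chi_a$ have distinct weights, and so do the $\chi_a\chi_b$ for unordered pairs $\{a,b\}$. Each $\chi_a\chi_a^c$ has finite order, so the isomorphism $\rho^c\simeq\rho^\vee$ gives $\chi_a^c=\chi_a^{-1}$. The polarization of $\rho$ is thus diagonal in our basis, and all the representations below are polarized.

Let $F_2$ be the fixed field of $\FF_n$. On $G_{F_2}$, the representation $\rho$ is irreducible and is induced from a character of the abelian extension $M/F_2$. It is automorphic by \cite{AC} Chapter 3, Theorem 6.2. So $\rho$ is automorphic by Paragraph \ref{basechange}.

The irreducible components of $\wedge^2\rho$ correspond to the orbits of $\Delta$ on unordered pairs. This gives the last assertion. Fix a pair $\{a,b\}$. Its stabilizer is either trivial or generated by $x\mapsto a+b-x$. Together with $\FF_n$, it generates a normal subgroup of $\Delta$ whose fixed field $F_1$ is cyclic over $F$.

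Let $\sigma$ be the representation of $G_{F_1}$ on the span of the $z_{a+x}\wedge z_{b+x}$, $x\in\FF_n$. On $G_{F_2}$, it is irreducible and induced from $\chi_a\chi_b$. So $\sigma$ is automorphic, as before. The component attached to $\{a,b\}$ is $\Ind_{F_1}^F\sigma$, which is automorphic by \cite{AC} again.
\end{proof}

\begin{lemm}\label{example}
For any $\pi\in\Aa(F)$, there is a $2$-irreducible $\pi_0\in\Aa(F)$ which transfers and has the same weight and central character as $\pi$.
\end{lemm}

\begin{proof}
Choose a totally real cyclic extension $F'/F^+$ of degree $n-1$, and a place of $F^+$ which splits completely in $F'(\zeta_p)$. By the Grunwald--Wang theorem, $F'$ has a cyclic extension of degree $p$ which ramifies at exactly one of the places above it. Its Galois closure over $F^+$ is totally real, with group $\FF_p[\FF_n^\times]\rtimes\FF_n^\times$. This group has ${\rm Aff}$ as a quotient. We thus get a CM extension $M/F$ with group ${\rm Aff}$. Let $L$ be as in Lemma \ref{monomial}, and let $\delta$ be the determinant of $\Ind_L^F1$.

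For a CM field $L'$, let $T_{L'}$ be the compact group $\AA_{L'}^\times/L'^\times\AA_{L'^+}^\times$. By Hilbert's Theorem 90, it is the group of adelic classes of the norm one torus. Both $T_F$ and the archimedean part $T_{L,\infty}$ are closed subgroups of $T_L$, and their intersection is $T_{F,\infty}$.

The central character $\omega_\pi$ and $\delta$ are characters of $T_F$. For each embedding $j$ of $F$, distribute the integers $a_{j,1},\dots,a_{j,n}$ among the embeddings of $L$ above $j$, compatibly with $c$. This defines a character of $T_{L,\infty}$ which agrees with $\omega_\pi\delta$ on $T_{F,\infty}$. By Pontryagin duality, the two characters have a common extension $\chi$ to $T_L$.

This is an algebraic Hecke character with $\chi\chi^c=1$. The representation $\Ind_L^F\chi$ has the same weight and determinant as $\rho_{\pi,\iota}$. We conclude by Lemma \ref{monomial}.
\end{proof}

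\subsection{}

We now prove Theorem \ref{MAIN}. If $\pi$ is $2$-irreducible, Lemma \ref{example} and Theorem \ref{RIGID} show that it transfers. This gives a cuspidal $\Pi$, and proves case (2).

Suppose that $n$ is prime. By \cite{PT} Theorem 1.7, the representation $\rho=\rho_{\pi,\iota}$ is irreducible for $\ell$ in a set of positive density. We may assume that $\wedge^2\rho$ is reducible for one such $\ell$, since $\pi$ is $2$-irreducible otherwise.

Let $H$ be the neutral component of the Zariski closure of the image of $\rho$. It is not made of scalars, by regularity. As $n$ is prime, it acts either irreducibly or by $n$ distinct characters. In the first case, Gabber's theorem (\cite{Ka2} Theorem 1.6) says that its derived group is $\SL_n$ or lies in an orthogonal group. The former is excluded because $\wedge^2\rho$ is reducible. The latter is excluded by $2$-regularity, as in Lemma \ref{steinberg}.

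Hence $\rho=\Ind_L^F\chi$, where $L/F$ has degree $n$ and $\chi$ is algebraic. The weight of $\chi$ comes from the largest CM subfield of $L$, so regularity forces $L$ to be CM. The Galois group $\Delta\subset\mathfrak S_n$ of its normal closure is not $2$-transitive, since $\wedge^2\rho$ is regular and reducible. By Burnside's theorem on permutation groups of prime degree, we have $\FF_n\subset\Delta\subset{\rm Aff}$.

By Lemma \ref{monomial}, every irreducible component of $\wedge^2\rho$ is automorphic. The isobaric sum of the corresponding cuspidal representations satisfies \eqref{lift} at all places. This completes the proof of Theorem \ref{MAIN}.

\begin{thebibliography}{99}
\bibitem{AC} J.~Arthur, L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.
\bibitem{Av} G.~Avrunin, Generic cohomology for twisted groups, \emph{Trans. Amer. Math. Soc.} 268 (1981).
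\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, R.~Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).
\bibitem{BLL} R.~Bartlett, B.~V.~Le Hung, B.~Levin, Resolutions of spaces of crystalline representations and modularity, arXiv:2604.17466.
\bibitem{BK} C.~Bushnell, P.~Kutzko, Smooth representations of reductive $p$-adic groups: structure theory via types, \emph{Proc. London Math. Soc.} 77 (1998).
\bibitem{Ca} A.~Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, \emph{Duke Math. J.} 161 (2012); Monodromy and local-global compatibility for $l=p$, \emph{Algebra Number Theory} 8 (2014).
\bibitem{Cy} H.~Carayol, Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet, \emph{Contemp. Math.} 165 (1994).
\bibitem{Cr} X.~Caruso, Repr\'esentations semi-stables de torsion dans le cas $er<p-1$, \emph{J. reine angew. Math.} 594 (2006).
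\bibitem{CPSK} E.~Cline, B.~Parshall, L.~Scott, W.~van der Kallen, Rational and generic cohomology, \emph{Invent. Math.} 39 (1977).
\bibitem{Cl} L.~Clozel, Motifs et formes automorphes: applications du principe de fonctorialit\'e, in \emph{Automorphic forms, Shimura varieties, and $L$-functions I}, 1990.
\bibitem{CHT} L.~Clozel, M.~Harris, R.~Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, \emph{Publ. Math. IH\'ES} 108 (2008).
\bibitem{DP} L.~Dieulefait, A.~Pacetti, Connectedness of Hecke algebras and the Rayuela conjecture: a path to functoriality and modularity, arXiv:1402.6270.
\bibitem{EG} M.~Emerton, T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, 2023.
\bibitem{GHT} R.~Guralnick, F.~Herzig, P.~H.~Tiep, Adequate subgroups and indecomposable modules, \emph{J. Eur. Math. Soc.} 19 (2017).
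\bibitem{Ha} M.~Harris, The local Langlands conjecture for $\GL(n)$ over a $p$-adic field, $n<p$, \emph{Invent. Math.} 134 (1998).
\bibitem{He} G.~Henniart, Sur la fonctorialit\'e, pour $\GL(4)$, donn\'ee par le carr\'e ext\'erieur, \emph{Mosc. Math. J.} 9 (2009).
\bibitem{HV} G.~Henniart, M.-F.~Vign\'eras, A Satake isomorphism for representations modulo $p$ of reductive groups over local fields, \emph{J. reine angew. Math.} 701 (2015).
\bibitem{Hz} F.~Herzig, A Satake isomorphism in characteristic $p$, \emph{Compos. Math.} 147 (2011).
\bibitem{Ka1} N.~Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies 116, 1988.
\bibitem{Ka2} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, 1990.
\bibitem{KM} G.~Kemper, G.~Malle, The finite irreducible linear groups with polynomial ring of invariants, \emph{Transform. Groups} 2 (1997).
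\bibitem{Kh} C.~Khare, A local analysis of congruences in the $(p,p)$ case II, \emph{Invent. Math.} 143 (2001).
\bibitem{KW} C.~Khare, J.-P.~Wintenberger, Serre's modularity conjecture I, \emph{Invent. Math.} 178 (2009).
\bibitem{Kim} H.~Kim, Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$, \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem{Ki} M.~Kisin, Potentially semi-stable deformation rings, \emph{J. Amer. Math. Soc.} 21 (2008).
\bibitem{Lab} J.-P.~Labesse, Changement de base CM et s\'eries discr\`etes, in \emph{On the stabilization of the trace formula}, International Press, 2011.
\bibitem{La} M.~Larsen, Maximality of Galois actions for compatible systems, \emph{Duke Math. J.} 80 (1995).
\bibitem{LLLM} D.~Le, B.~V.~Le Hung, B.~Levin, S.~Morra, Local models for Galois deformation rings and applications, \emph{Invent. Math.} 231 (2023).
\bibitem{Ma} B.~Mazur, Modular curves and the Eisenstein ideal, \emph{Publ. Math. IH\'ES} 47 (1977).
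\bibitem{MS} A.~M\'inguez, V.~S\'echerre, Local transfer for quasi-split classical groups and congruences mod $\ell$, with an appendix by G.~Henniart, arXiv preprint, 2023.
\bibitem{NT} J.~Newton, J.~Thorne, Symmetric power functoriality for holomorphic modular forms I, II, \emph{Publ. Math. IH\'ES} 134 (2021).
\bibitem{PT} S.~Patrikis, R.~Taylor, Automorphy and irreducibility of some $l$-adic representations, \emph{Compos. Math.} 151 (2015).
\bibitem{Ta} R.~Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations II, \emph{Publ. Math. IH\'ES} 108 (2008).
\bibitem{Th} J.~Thorne, A $2$-adic automorphy lifting theorem for unitary groups over CM fields, \emph{Math. Z.} 285 (2017).
\bibitem{Va} P.~Valabrega, A few theorems on completion of excellent rings, \emph{Nagoya Math. J.} 61 (1976).
\bibitem{Vi1} M.-F.~Vign\'eras, Induced $R$-representations of $p$-adic reductive groups, \emph{Selecta Math.} 4 (1998).
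\bibitem{Vi2} M.-F.~Vign\'eras, Correspondance de Langlands semi-simple pour $\GL(n,F)$ modulo $\ell\neq p$, \emph{Invent. Math.} 144 (2001).
\bibitem{Wa} A.~Wagner, Collineation groups generated by homologies of order greater than $2$, \emph{Geom. Dedicata} 7 (1978).
\end{thebibliography}

\end{document}
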